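\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{The range of sharp Fourier decay for real analytic hypersurfaces, and a counterexample to a conjecture of Iosevich and Sawyer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Greenblatt proved that the Fourier decay of a real analytic hypersurface measure in $\R^{n+1}$ is given by a sublevel set growth index $g$ when $g<\frac1{n+1}$. We extend this sharp estimate to $g<\min(\frac12,\frac{n}{(n+1)(n-2)})$. For $n\ge5$ we show that it can fail when $g$ exceeds this threshold by $O(n^{-3})$. For all $g\le\frac12$ and in every dimension, the decay exponent is at least $g-\frac{g^3}{2(1-g)}$, and the coefficient $\frac12$ of $g^3$ is asymptotically best possible. Estimates for indicator functions and lattice point discrepancy follow. Our examples disprove, in $\R^6$ and all higher dimensions, the conjecture of Iosevich and Sawyer characterizing $L^p$ bounds for maximal averages by integrability of the distance to hyperplanes.
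\end{abstract}

\section{Background and Statements of Results}

\subsection{Preliminaries}

Throughout, $n\ge3$ and $D\subset\R^{n+1}$ is a bounded open set lying on one side of its real analytic boundary. We write $\mu$ for surface measure and $m$ for Lebesgue measure. After a rigid motion taking a point $x_0\in\partial D$ to the origin, $\partial D$ is locally the graph of a real analytic $f\not\equiv0$ with $f(0)=0$ and $\nabla f(0)=0$. By resolution of singularities [AGuV], there are a rational $g_{x_0}>0$ and an integer $k_{x_0}\ge0$ such that for small $r$
\[m(\{x:|x|<r,\ |f(x)|\le\epsilon\})\sim\epsilon^{g_{x_0}}|\ln\epsilon|^{k_{x_0}}\qquad(\epsilon\to0).\tag{1.1}\]
Here $\sim$ means comparable up to constants. We call $g_{x_0}$ the \emph{index} of $f$. The function $|f|^{-\sigma}$ is integrable near the origin exactly when $\sigma<g_{x_0}$. Put $g=\inf_{x\in\partial D}g_x$, and let $k$ be the largest $k_x$ among points with $g_x=g$ (zero if there are none).

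Greenblatt [G1] showed that $(g,k)$ gives the Fourier decay of $\mu$ when $g<\frac1{n+1}$. For $g>\frac1{n+1}$ he obtained the exponent $\frac1{n+1}$, and he left open whether this threshold can be improved. One would hope to replace it by $\frac12$. We will see that this is possible for $n=3$ and impossible for every $n\ge5$.

Let $d$ be the order of the zero of $f$. Let $g'_{x_0}$ be the supremum of the indices of the restrictions of $f$ to two-dimensional subspaces on which $f$ still has order $d$. Our local threshold is
\[\theta_{x_0}=\min\Big(\frac12,\ \frac13+\frac1d,\ \frac1{n+1}+g'_{x_0}\Big).\tag{1.2}\]
Two thresholds depending only on the dimension are
\[\theta_n=\min\Big(\frac12,\ \frac1{n+1}+\frac2{(n+1)(n-2)}\Big),\qquad
\Theta_n=\frac1{n+1}+\frac1{\lfloor(n+1)(n-3)/2\rfloor}\quad(n\ge5).\]
Thus $\theta_3=\frac12$, $\theta_4=\frac25$, $\theta_5=\frac5{18}$, $\Theta_5=\frac13$, and $\Theta_n-\theta_n=O(n^{-3})$. Lemma 3.3 will show that
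\[\theta_{x_0}>g_{x_0}\ \text{ if }g_{x_0}<\theta_n,\qquad\theta_{x_0}\ge\theta_n\ \text{ if }g_{x_0}\ge\theta_n.\tag{1.3}\]

Above the threshold we use the continuous nondecreasing function $\Gamma_n$ defined by
\[\frac1{\Gamma_n(g)}=h+\max_{2\le j\le n+1}\frac{2(j-h)_+}{j(j-1)},\qquad h=\frac1g,\tag{1.4}\]
where $j$ runs over integers. One has $\Gamma_n(g)>\frac1{n+1}$ for $g>\frac1{n+1}$, and $\Gamma_n(g)=\frac12$ for $g\ge\frac23$. Since $4(j-h)(h-1)\le(j-1)^2$, one also has
\[\Gamma_n(g)\ge g-\frac{g^3}{2(1-g)}\qquad(g\le\tfrac12).\tag{1.5}\]
Finally, put $\alpha_n(g)=\max(\min(g,\theta_n),\Gamma_n(g))$.

\subsection{Lattice point discrepancy}

Suppose $D$ is given in polar coordinates by $r<r_0(\omega)$, with $r_0$ positive and real analytic. Let $N(s)$ count the lattice points in $s\overline D$. For such domains, a bound $\hat\mu(\xi)=O(|\xi|^{-\alpha})$ implies
\[N(s)-s^{n+1}m(D)=O\big(s^{\,n-\frac{\alpha}{n+1-\alpha}}\big).\tag{1.6}\]
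See [ShS, pp.~383--384], and [G1], which also surveys the history of the problem. Theorem 1.4 below therefore gives the following.

\begin{theorem}
For such $D$, $(1.6)$ holds for every $0<\alpha<\alpha_n(g)$. It holds with $\alpha=g$ if $g<\theta_n$ and $k=0$.
\end{theorem}

This improves Theorem 1.1 of [G1] whenever $g>\frac1{n+1}$. For example, when $g\ge\frac23$ the exponent $n-\frac1{n^2+2n}$ there becomes $n-\frac1{2n+1}+\epsilon$.

\subsection{Maximal averages}

For a smooth hypersurface $S$ with surface measure $\mu$ and a cutoff function $\phi$, let
\[\mathcal Mu(x)=\sup_{s>0}\Big|\int_Su(x-sy)\phi(y)\,d\mu(y)\Big|.\]
Iosevich and Sawyer [ISa2] proved that if $\mathcal M$ is bounded on $L^p$ for every $\phi$, then ${\rm dist}(\cdot,P)^{-1/p}$ is locally integrable on $S$ for each hyperplane $P$ missing the origin. Conjecture 1 of [ISa1] asserts the converse for $p>2$. It is known for convex hypersurfaces of finite line type [ISa1], for analytic surfaces in $\R^3$ [IkKeM] [LLOO], and for a class of hypersurfaces in $\R^4$ [IkT].

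\begin{theorem}
For each $n\ge5$ there are a compact real analytic hypersurface $S\subset\R^{n+1}$ and an open interval of exponents $p>2$ for which the following both hold.
\begin{enumerate}
\item $\int_S{\rm dist}(x,P)^{-1/p}\,d\mu(x)<\infty$ for every hyperplane $P$.
\item The operator $\mathcal M$ with $\phi=1$ is unbounded on $L^p(\R^{n+1})$.
\end{enumerate}
\end{theorem}

The integrals in part 1 are not bounded uniformly in $P$. That such uniformity is necessary for boundedness of $\mathcal M$ was observed in [LLOO]. The second conjecture of [ISa1], which assumes uniform Fourier decay, is unaffected by our examples.

\subsection{Fourier transforms of indicator functions}

\begin{theorem}
The following hold, where $|\xi|>2$.
\begin{enumerate}
\item If $g<\theta_n$, then $|\widehat{\chi_D}(\xi)|\le C|\xi|^{-1-g}(\ln|\xi|)^k$.
\item For any $D$ and any $\alpha<\alpha_n(g)$, one has $|\widehat{\chi_D}(\xi)|\le C|\xi|^{-1-\alpha}$.
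\item For each $n\ge5$ and $\eta>0$ there is a $D$ with $g<\Theta_n+\eta$ for which the estimate $|\widehat{\chi_D}(\xi)|\le C|\xi|^{-1-\alpha}$ fails for some $\alpha<g$.
\end{enumerate}
\end{theorem}

The power in part 1 is optimal by Theorem 1.2 of [G1]. Part 1 also removes the extra logarithm which appears in that theorem at $g=\frac1{n+1}$. We do not know whether part 1 remains true for $\theta_n\le g\le\Theta_n$ when $n\ge5$, or for $\frac25\le g<\frac12$ when $n=4$.

\subsection{Fourier transforms of hypersurface measures}

Our main result is local.

\begin{theorem}
In parts 1 and 2, $|\xi|>2$ and $\phi$ is smooth and supported sufficiently near $x_0$. In parts 3 and 4, $\phi$ is any nonnegative cutoff function with $\phi(x_0)>0$.
\begin{enumerate}
\item If $g_{x_0}<\theta_{x_0}$, and in particular if $g_{x_0}<\theta_n$, then $|\widehat{\phi\mu}(\xi)|\le C|\xi|^{-g_{x_0}}(\ln|\xi|)^{k_{x_0}}$.
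\item If $\alpha<\min(g_{x_0},\theta_{x_0})$ or $\alpha<\Gamma_n(g_{x_0})$, then $|\widehat{\phi\mu}(\xi)|\le C|\xi|^{-\alpha}$.
\item For each $n\ge5$ and $\eta>0$ there is a hypersurface with $\theta_{x_0}=\Theta_n$ and $g_{x_0}<\theta_{x_0}+\eta$ for which $|\widehat{\phi\mu}(\xi)|\le C|\xi|^{-\alpha}$ fails for some $\alpha<g_{x_0}$.
\item There is a sequence of real analytic hypersurfaces, of increasing dimension and with $g_{x_0}\to0$, for which this estimate fails with $\alpha=g_{x_0}-(\frac12-o(1))g_{x_0}^3$.
\end{enumerate}
\end{theorem}

By part 3, the threshold $\theta_{x_0}$ cannot be raised by any positive constant in any dimension $n\ge5$. By part 4, the loss in $(1.5)$ is asymptotically sharp.

For $n=2$ the sharp estimate follows from Karpushkin's stability theorem [Ka]; see [IkM] for smooth surfaces. In higher dimensions, results beyond the range of [G1] are known under convexity [BrNaW] [G3], under a nondegeneracy condition on the Newton polyhedron [G2], and for polynomial graphs in $\R^4$ with vanishing Gaussian curvature [IkT]. The stationary set method of Basu, Guo, Zhang and Zorin-Kranich [BaGuZhZo], adapted to analytic phases in [LLOO], bounds $\widehat{\phi\mu}$ by the largest measure of a slab. What remains is to compare arbitrary slabs with the tangent one.

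\subsection{Stability of integrals}

For a neighborhood $Q$ of the origin in $\R^n$ and an affine function $\ell$, put
\[V(\ell,\epsilon)=m(\{x\in Q:|f(x)+\ell(x)|\le\epsilon\}).\]

\begin{theorem}
In each of the following cases there are $Q$ and $C$ such that $V(\ell,\epsilon)\le C\epsilon^\alpha|\ln\epsilon|^l$ for all affine $\ell$ and all $0<\epsilon\le\frac12$.
\begin{enumerate}
\item $g_{x_0}<\theta_{x_0}$ and $(\alpha,l)=(g_{x_0},k_{x_0})$.
\item $\alpha<\min(g_{x_0},\theta_{x_0})$ and $l=0$.
\item $\alpha<\Gamma_n(g_{x_0})$ and $l=0$.
\end{enumerate}
\end{theorem}

The proof averages over an arc of perturbations $\ell_t$. A Vandermonde argument like that of [G1], applied to $t$ rather than to $x$, gives the term $\frac1{n+1}$ in $(1.2)$. The term $g'_{x_0}$ comes from enlarging sublevel sets inside parallel planes at the same time. The two-variable lemma used for this extends the stability theorems of [Ka] and [PSSt], apart from endpoints, to a comparison of two arbitrary levels. Its use of a unique large cluster of roots follows Phong, Stein and Sturm [PSSt].

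The examples adapt Varchenko's observation [V] that a perturbation can turn a point zero of a sum of squares into a sphere of zeros. We place such spheres around the moment curve and use its osculating hyperplanes. Greenblatt [G4] has a related example in which a singular density concentrates near a twisted cubic.

\section{The reduction to arcs of perturbations}

\subsection{Preliminary facts}

We use three facts about globally subanalytic sets and functions.

(S1) The volume of the members of a subanalytic family of bounded sets is a polynomial in subanalytic functions of the parameters and logarithms of such functions [CLR].

(S2) The structure $\R_{\rm an,exp}$ is o-minimal [DMM]. Thus the members of a subanalytic family of subsets of $\R$ have boundedly many components. Also, a volume as in (S1) changes monotonicity in any one parameter boundedly many times.

(S3) Given finitely many subanalytic functions on a closed box $K\subset\R^N$, there are finitely many maps $\pi:[0,c]^N\to K$, analytic on the closed cube and with $c<1$, with the following properties. The union of the sets $\pi((0,c)^N)$ is dense in $K$. On $(0,c)^N$, each function composed with $\pi$ is either zero or a monomial with integer exponents times a unit, that is, a nonvanishing analytic function on the closed cube. This is the rectilinearization theorem [P]; see also [BiM].

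From now on $Q$ is a small closed box centered at the origin, in suitable linear coordinates. By \L ojasiewicz's gradient inequality, an analytic function is locally constant on its critical set. Applying this to each $\partial_if$ and to $f$, we may assume that
\[x\in Q,\ \nabla^2f(x)=0\quad\Longrightarrow\quad f(x)=0,\ \nabla f(x)=0.\tag{2.1}\]
We may take $\alpha$ rational with $0<\alpha\le\frac12$. We write $\Phi(\epsilon)=\epsilon^\alpha(\ln(2+1/\epsilon))^l$, so that $\Phi(R\epsilon)\le R^\alpha\Phi(\epsilon)$ for $R\ge1$.

\subsection{The proof of the Fourier estimates, assuming Theorem 1.5}

This is the argument of [BaGuZhZo] and [LLOO]. For $\lambda>2$, Fubini's theorem gives
\[2\sin(1)\int_Qe^{\pm i\lambda(f+\ell)}\,dx=\int_\R e^{\pm i\tau}\,V(\ell-\tau/\lambda,1/\lambda)\,d\tau.\]
The second factor on the right has compact support in $\tau$, and by (S2) it has boundedly many intervals of monotonicity. Hence the integral is $O(\Phi(1/\lambda))$, uniformly in $\ell$.

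A smooth amplitude supported in the interior of $Q$ has an absolutely convergent Fourier series, whose terms only change $\ell$. Unless $|\xi_{n+1}|\sim|\xi|$, integration by parts gives rapid decay. This proves parts 1 and 2 of Theorem 1.4.

If $\nu$ is the outer normal, the divergence theorem gives
\[\widehat{\nu_j\mu}(\xi)=-i\xi_j\widehat{\chi_D}(\xi).\tag{2.2}\]
A partition of unity and $(1.3)$ now give parts 1 and 2 of Theorem 1.3, as well as Theorem 1.1.

\subsection{Analytic arcs}

Given an analytic arc $\ell_t$ of affine functions with $\ell_0=0$, and a small $T>0$, put
\[H(x,\tau)=f(x)+\ell_{Te^\tau}(x),\qquad\bar V(\epsilon)=m(\{(x,\tau)\in Q\times[0,1]:|H|\le\epsilon\}).\]

\begin{lemma}
Suppose that for each such arc there is a $C$ with $\bar V(\epsilon)\le C\Phi(\epsilon)$ for all small $T$ and all $\epsilon>0$. Then $V(\ell,\epsilon)\lesssim\Phi(\epsilon)$ for all affine $\ell$ and $0<\epsilon\le\frac12$.
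\end{lemma}

\begin{proof}
We first check the estimate as $t\to0^+$ along any analytic arc $(\ell_t,\epsilon_t)$ with $\epsilon_t>0$ for $t>0$. If $\ell_0\ne0$, then by $(2.1)$ the function $f+\ell_0$ has a nonzero derivative of order at most two at each point of $Q$. The sublevel form of Van der Corput's lemma then gives $V(\ell,\epsilon)\lesssim\epsilon^{1/2}$ for $\ell$ near $\ell_0$. If $\ell_0=0$, then by (S1) the function $v(t)=V(\ell_t,\epsilon_t)$ either vanishes for small $t$ or is asymptotic to some $ct^a|\ln t|^b$. Hence
\[v(T)\lesssim\int_0^1v(Te^\tau)\,d\tau\le\bar V(C\epsilon_T)\lesssim\Phi(\epsilon_T).\]

When $\ell$ has a large coefficient, $V\lesssim\epsilon$. So we may restrict $(\ell,\epsilon)$ to a box $K$. Since $V$ is continuous, it suffices to work in one chart $\pi$ from (S3), applied to $\epsilon$ and the functions in (S1). There $\epsilon$ is a monomial in $y$ times a unit. After replacing each $y_i$ by a power, we have a finite sum
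\[G(y):=\epsilon^{-\alpha}V=\sum_\gamma b_\gamma(y)\prod_i(\ln y_i)^{\gamma_i},\]
where each $b_\gamma$ is an analytic function divided by a monomial.

For a set $I$ of indices, consider the arcs on which $y_i=t^{w_i}$ for $i\in I$, with arbitrary positive integers $w_i$, and the other variables are fixed. On these arcs $G=O(|\ln t|^l)$, and $G=O(1)$ if $\epsilon$ does not tend to zero. The products of logarithms are linearly independent over meromorphic functions. Comparing leading terms therefore shows three things:
\begin{itemize}
\item each $b_\gamma$ is analytic, as one sees by taking $I=\{i\}$;
\item $b_\gamma$ vanishes on $\{y_i=0\text{ for }i\in I\}$ if $\sum_{i\in I}\gamma_i>l$;
\item $b_\gamma$ vanishes on $\{y_i=0\}$ if $\gamma_i>0$ and $y_i$ does not divide $\epsilon$.
\end{itemize}
Let $R_i$ be the operation of setting $y_i=0$. Then $b_\gamma=\sum_Ib_{\gamma,I}$, where $b_{\gamma,I}=\prod_{i\in I}R_i\prod_{i\notin I}(1-R_i)b_\gamma$, and $|b_{\gamma,I}|\lesssim\prod_{i\notin I}y_i$. So $b_{\gamma,I}$ contributes $O(\prod_{i\in I}|\ln y_i|^{\gamma_i})$ to $G$. If $b_{\gamma,I}\ne0$, this product has at most $l$ factors, each $O(|\ln\epsilon|)$. Thus $G\lesssim|\ln\epsilon|^l$.
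\end{proof}

Now fix an arc $\ell_t\not\equiv0$; the zero arc is covered by $(1.1)$. Constants may depend on the arc but not on $T$. The span of the coefficients of $\ell_t$ has a basis $c_i(t)=t^{a_i}(1+O(t))$, with $0<a_1<\dots<a_r$ and $r\le n+1$. Thus $\ell_t=\sum_ic_i(t)\psi_i$ for linearly independent affine functions $\psi_i$. Write $H_j=\partial_\tau^jH$. For $j\ge1$ this is affine in $x$, and
\[H_j=\sum_{i=1}^r(a_i^j+O(T))\,t^{a_i}\psi_i(x),\qquad t=Te^\tau.\tag{2.3}\]
Put $\Lambda(x)=\max_iT^{a_i}|\psi_i(x)|$.

\begin{lemma}
For small $T$ the following hold, with $\tau\in[0,1]$.
\begin{enumerate}
\item $\max_{1\le j\le n+1}|H_j|\sim\Lambda$, $|H_{n+2}|\lesssim\Lambda$, and $|f|\le|H|+C\Lambda$.
\item There is an $a'\in(0,\infty]$ with $|\nabla_xH_j|\sim T^{a'}$ for $1\le j\le n+1$. If $v$ lies in a fixed subspace of dimension $s$, then $|\partial_vH_j|\lesssim\max_{1\le i\le s}|\partial_vH_i|$ for these $j$.
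\item For fixed $x$ and $1\le j\le n+1$, the set of $\tau$ with $|H_{j-1}|\le a$ and $|H_j|\ge b$ has measure $O(a/b)$.
\item If $\rho\le1$ and $|H_j(x,\tau_0)|\le\lambda\rho^{-j}$ for $0\le j\le n+1$, then $|H_j(x,\tau)|\lesssim\lambda\rho^{-j}$ for $0\le j\le n+2$ and $|\tau-\tau_0|\le\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows from $(2.3)$ and the invertibility of Vandermonde matrices. For part 2, expand the linear part of $\ell_t$ in the same way. Its restriction to a subspace of dimension $s$ has an expansion with at most $s$ terms, so $s$ derivatives suffice. In part 3, the set consists of boundedly many intervals by (S2), each of length at most $2a/b$. Part 4 follows from Taylor's formula, because $|H_{n+2}|\lesssim\Lambda\lesssim\lambda\rho^{-n-1}$.
\end{proof}

\section{The comparison of sublevel sets in two variables}

\subsection{Preliminary lemma on polynomials}

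Let $P$ be a real monic polynomial of degree $d\ge2$ with roots $r_1,\dots,r_d$, always counted with multiplicity. Let $\Delta(y,\rho)$ denote a closed complex disk, and put
\[S(y,\rho)=\prod_i(|y-r_i|+\rho),\qquad L(\epsilon)=m(\{y\in\R:|P(y)|\le\epsilon\}).\]
Then $|P|\le S(y,\rho)$ on $\Delta(y,\rho)$. For real $y$, some point of $[y-\rho,y+\rho]$ is at distance $\gtrsim\rho$ from all the roots. So $S(y,\rho)\le C_0\max_{[y-\rho,y+\rho]}|P|$, with $C_0\ge1$ depending only on $d$.

Suppose $0<\epsilon\le\lambda$ and $L(\epsilon)>0$. The longest interval $[y-\rho,y+\rho]$ in $\{|P|\le\epsilon\}$ satisfies
\[\rho\gtrsim L(\epsilon),\qquad S(y,\rho)\le C_0\epsilon.\tag{3.1}\]
Choose $\rho'\ge\rho$ with $S(y,\rho')=C_0\lambda$. Then $L(C_0\lambda)\ge2\rho'$ and $S(y,\rho')\le(\rho'/\rho)^dS(y,\rho)$. Hence
\[L(\epsilon)\lesssim(\epsilon/\lambda)^{1/d}L(C_0\lambda).\tag{3.2}\]

Now let $\frac1d<\beta<\frac2d$, with $1/\beta$ not an integer. Let $p$ be the least integer exceeding $1/\beta$, so that $d/2<p\le d$ and $p\ge2$. Let $\epsilon_*=S(y_*,\rho_*)$ be the minimum of $S(y,\rho)$ over disks with real center containing at least $p$ roots. Note that $\epsilon_*\ge\rho_*^d$. For $\epsilon\ge0$ define, with respect to area measure,
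\[W(\epsilon)=\Big(\int_\C(|P(w)|^2+\epsilon^2)^{-\beta}\,dm(w)\Big)^{1/2}.\]

\begin{lemma}
With constants depending only on $d$ and $\beta$, the following hold.
\begin{enumerate}
\item $W(\epsilon)\sim\bar\rho\,\bar\epsilon^{\,-\beta}$, where $\bar\epsilon=\max(\epsilon,\epsilon_*)$ and $S(y_*,\bar\rho)=\bar\epsilon$. If $\bar\epsilon=0$, then $W(\epsilon)=\infty$.
\item $L(\epsilon)\epsilon^{-\beta}\lesssim W(\epsilon)$ for $\epsilon>0$.
\item If $0<\epsilon\le\lambda$ and $\epsilon_*>C_0\lambda$, then $W(\epsilon)\sim W(\lambda)$ and $L(\epsilon)\epsilon^{-\beta}\lesssim L(C_0\lambda)\lambda^{-\beta}$.
\item If $\lambda>0$ and $\epsilon_*\le C_0\lambda$, then $W(\lambda)\lesssim L(C_0\lambda)\lambda^{-\beta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\rho_*>0$ and $\eta>0$ is a small constant, then no disk of radius $\eta\rho_*$ contains $p$ roots. Indeed, since $2p>d$, such a disk would share a root with its conjugate and another with $\Delta(y_*,\rho_*)$. It would then lie in some $\Delta(y,2\eta\rho_*)$ with $y$ real and $|y-y_*|\le2\rho_*$. This gives $S(y,2\eta\rho_*)\lesssim\eta^p\epsilon_*$, contradicting minimality.

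If $\bar\epsilon=0$, there is a root of multiplicity at least $p$, and $W=\infty$ because $p\beta>1$. Otherwise the lower bound in part 1 comes from integrating over $\Delta(y_*,\bar\rho)$.

For the upper bound, let $\Delta'\subset\Delta(y_*,10R)$ be a disk of radius $\eta R/2$ whose double contains fewer than $p$ roots. On $\Delta'$ we have
\[|P(w)|\gtrsim S(y_*,R)\prod_{r_i\in2\Delta'}|w-r_i|/R.\]
Since $(p-1)\beta<1$, H\"older's inequality gives $\int_{\Delta'}|P|^{-2\beta}\lesssim R^2S(y_*,R)^{-2\beta}$.

For $R=2^j\bar\rho$ with $j\ge0$, the annulus $2R\le|w-y_*|\le4R$ is covered by boundedly many such disks, because at most $d-p<p$ roots lie outside $\Delta(y_*,\rho_*)$. Moreover $S(y_*,R)\gtrsim2^{jp}\bar\epsilon$. So the annuli contribute a geometric series with sum $O(\bar\rho^2\bar\epsilon^{-2\beta})$. On $\Delta(y_*,2\bar\rho)$ we use the trivial bound if $\epsilon\ge\epsilon_*$. If $\epsilon<\epsilon_*$, we cover by disks $\Delta'$ with $R=\rho_*$ and use the first paragraph. This proves part 1.

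Part 2 follows by integrating over the disk $\Delta(y,\rho)$ from $(3.1)$. In part 3, the first assertion follows from part 1. For the second, take $y,\rho,\rho'$ as in the proof of $(3.2)$. Since $S(y,\rho')<\epsilon_*$, the disk $\Delta(y,\rho')$ contains fewer than $p$ roots. So $S(y,\rho')\lesssim(\rho'/\rho)^{p-1}S(y,\rho)$, which gives $\rho'/\rho\gtrsim(\lambda/\epsilon)^\beta$. For part 4, apply part 1 to $W(C_0\lambda)\sim W(\lambda)$ and note that $L(C_0\lambda)\ge2\bar\rho$.
\end{proof}

\subsection{The two-variable estimate}

\begin{lemma}
Let $F(x,y,\omega)$ be real analytic near the origin of $\R\times\R\times\R^N$. Suppose $F(x,y,0)$ and $F(0,y,0)$ both have a zero of order $d\ge2$ at the origin, and let $\beta>0$ be less than the index of $F(x,y,0)$. Then there are arbitrarily small rectangles $I\times J$ centered at the origin, and constants $c,C>0$, such that for $|\omega|\le c$ and $0<\epsilon\le\lambda\le c$,
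\[m(\{(x,y)\in I\times J:|F|\le\epsilon\})\le C(\epsilon/\lambda)^\beta\,m(\{(x,y)\in I\times J:|F|\le C\lambda\}).\tag{3.3}\]
The same estimate holds on each segment $\{x\}\times J$ with $1/d$ in place of $\beta$.
\end{lemma}

\begin{proof}
By Weierstrass preparation we may replace $F$ by a monic polynomial $P_{x,\omega}(y)$ of degree $d$. Its coefficients are holomorphic in $(x,\omega)$ and real at real points. Given $J$, the real sublevel sets in question lie in $J$ once $I$ and $c$ are small. So $(3.2)$ gives the last assertion, and gives $(3.3)$ when $\beta\le1/d$. The index is at most $2/d$. Increasing $\beta$ slightly, we may therefore assume that Lemma 3.1 applies.

Berndtsson's theorem [Be, Theorem 1.1] says the following. On a pseudoconvex domain with a plurisubharmonic weight, the logarithm of the weighted Bergman kernel of the slices, taken on the diagonal, is plurisubharmonic or identically $-\infty$. Apply it to the weight $\beta\ln(|P_{x,\omega}(w)|^2+\epsilon^2)$, with $x$ in a complex disk and $w\in\C$. Since $\beta d<2$, the weighted Bergman space of a slice contains only constants, so its kernel is $W(\epsilon)^{-2}$. Thus
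\[u^{\omega,\epsilon}(x)=-\ln W(\epsilon),\qquad W\text{ formed from }P_{x,\omega},\]
is subharmonic in $x$ or identically $-\infty$. It is uniformly bounded above.

Normalize Riesz measures so that $\ln|x|$ has mass one. Suppose $u^{0,0}$ had mass at least one at the origin, or were identically $-\infty$. Then $u^{0,0}(x)\le\ln|x|+C$, and part 1 of Lemma 3.1 would give, for small real $x$,
\[\int_J|P_{x,0}|^{-\beta}dy\gtrsim\rho_*\epsilon_*^{-\beta}\gtrsim1/|x|.\]
(When $\rho_*=0$ the integral is infinite.) This contradicts the hypothesis on $\beta$, which is not used again. So for small $a$ the mass of $\Delta(0,4a)$ is less than one. Put $I=[-a,a]$.

Wherever $u^{0,0}(x)>-\infty$, the polynomial $P_{x,0}$ has no root of multiplicity $p$ or more. Uniform integrability then gives $u^{\omega,\epsilon}(x)\to u^{0,0}(x)$ as $(\omega,\epsilon)\to0$. These subharmonic functions therefore converge in $L^1_{\rm loc}$, and their Riesz measures converge weakly. So for small $c$, each $u=u^{\omega,\epsilon}$ has the form
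\[u(x)=\int\ln|x-\zeta|\,d\nu(\zeta)+O(1)\qquad(x\in I),\]
where $\nu\ge0$ has mass at most a fixed $\nu_0<1$. If $u_{I'}$ denotes the mean over an interval $I'\subset I$, it follows that
\[\int_{I'}|u-u_{I'}|\lesssim m(I'),\qquad\int_{I'}e^{-u}\lesssim m(I')e^{-u_{I'}}.\tag{3.4}\]
Indeed, these hold for $\nu_1\ln|x-\zeta|$ uniformly in $\zeta\in\C$ and $0\le\nu_1\le\nu_0$, and they pass to $u$ by Jensen's inequality.

Let $E=\{x\in I:\epsilon_*\le C_0\lambda\}$. For $x\in E$, some $p$ roots lie in a disk of radius $(C_0\lambda)^{1/d}$. Since $u^{0,0}$ is finite almost everywhere on $I$, we have $m(E)\le m(I)/4$ when $c$ is small. The Calder\'on--Zygmund decomposition covers almost all of $E$ by disjoint intervals $I'\subset I$ in which $E$ has density between $\frac14$ and $\frac12$.

On $I'\setminus E$ the functions $u^{\omega,\epsilon}$ and $u^{\omega,\lambda}$ differ by $O(1)$, by part 3 of Lemma 3.1. By $(3.4)$, so do their means over $I'$. By Chebyshev's inequality, $u^{\omega,\lambda}$ is within $O(1)$ of its mean on half of $E\cap I'$. Using parts 2 and 4 of Lemma 3.1, we get
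\[\epsilon^{-\beta}\int_{I'}L(\epsilon)\,dx\lesssim\int_{I'}W(\epsilon)\,dx\lesssim m(I')e^{-u^{\omega,\lambda}_{I'}}\lesssim\int_{E\cap I'}W(\lambda)\,dx\lesssim\lambda^{-\beta}\int_{I'}L(C_0\lambda)\,dx.\]
Off $E$ the corresponding inequality holds pointwise, by part 3 of Lemma 3.1. Adding gives $(3.3)$.
\end{proof}

\begin{lemma}
For the function $f$ of section 1.1 one has $1/d\ge g_{x_0}/n$ and $g'_{x_0}\ge2g_{x_0}/n$. Consequently $(1.3)$ holds.
\end{lemma}

\begin{proof}
The first inequality follows from $|f(x)|\lesssim|x|^d$. By $(3.2)$, $g'_{x_0}\ge1/d$. If the second inequality fails, choose $\beta\in(g'_{x_0},2g_{x_0}/n)$ with $1/\beta$ not an integer. Then $\frac1d<\beta<\frac2d$.

Take coordinates $(x',y)\in\R^{n-1}\times\R$ in which $f$ has order $d$ on the $y$-axis, and let $P_{x'}(y)$ be its Weierstrass polynomial. For a real unit vector $v\in\R^{n-1}$, let $u_v(\zeta)=-\ln W(0)$, with $W$ formed from $P_{\zeta v}$. If $u_v$ had mass less than one at the origin, the last proof would give $(3.3)$ on the plane spanned by $v$ and the $y$-axis. Taking $\lambda=c$ would then give $g'_{x_0}\ge\beta$, which is false. So $u_v-\ln|\zeta|$ is subharmonic or identically $-\infty$. By the maximum principle it is bounded above uniformly in $v$.

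Thus for small real $x'$, either $\rho_*=0$ or $\epsilon_*\lesssim(\rho_*|x'|)^{1/\beta}$. In the second case $\epsilon_*\ge\rho_*^d\ge\rho_*^{2/\beta}$ gives $\rho_*\lesssim|x'|$. For $\sigma=n\beta/2$ we obtain
\[\int_J|P_{x'}|^{-\sigma}dy\ge\rho_*\epsilon_*^{-\sigma}\gtrsim\rho_*^{1-n/2}|x'|^{-n/2}\gtrsim|x'|^{1-n}.\]
In the first case the integral is infinite. So $|f|^{-\sigma}$ is not locally integrable, although $\sigma<g_{x_0}$. This is a contradiction.

Finally, $(1.3)$ follows from the two inequalities, since $\theta_n(1-\frac2n)\le\frac1{n+1}$ and $\theta_n(1-\frac1n)\le\frac13$.
\end{proof}

\section{The proof of Theorem 1.5}

By Lemma 2.1 it suffices to show that $\bar V\lesssim\Phi$ for the fixed arc. We will use the function
\[E(\rho)=\max_{1\le j\le n+1}|H_j(x,\tau)|\rho^j.\]
When $\Lambda(x)>0$, we define $\delta=\delta(x,\tau)$ by $E(\delta)=\epsilon$. If $\Lambda\ge C\epsilon$ with $C$ large, part 1 of Lemma 2.2 shows that
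\[\delta\le1,\qquad\epsilon\delta^{-1}\lesssim\Lambda\lesssim\epsilon\delta^{-n-1}.\tag{4.1}\]

\subsection{The proof of parts 1 and 2}

In both cases $\alpha<\theta_{x_0}$, and $m(\{x\in Q:|f|\le\epsilon\})\lesssim\Phi(\epsilon)$ for small $Q$. Put $\beta_0=0$ and $\beta_1=1/d$. Choose $0<\beta_2<g'_{x_0}$ with $\alpha<\frac1{n+1}+\beta_2$. For $1\le q\le n+1$, let $s(q)$ be $0$ if $q\le2$, be $1$ if $q=3$, and be $2$ if $q\ge4$. By $(1.2)$,
\[c_0:=\min_q\,(1+q\beta_{s(q)}-q\alpha)>0.\tag{4.2}\]

Choose linear coordinates in which $f$ has order $d$ on the $x_n$-axis and index greater than $\beta_2$ on the $(x_{n-1},x_n)$-plane. Apply Lemma 3.2 to
\[F=(f+\ell)^2+(\ell')^4+(\ell'')^4.\]
The parameters are $x_1,\dots,x_{n-2}$ and the coefficients of the affine functions $\ell,\ell',\ell''$. When they vanish $F=f^2$, whose order is $2d$ and whose index on the plane exceeds $\beta_2/2$.

We obtain a box $Q$ with the following property. Let $s=1$ or $2$, and let $\Pi$ be an $s$-plane parallel to the last $s$ axes. If $R\ge1$, and if $R\epsilon$ and the coefficients of $\ell,\ell',\ell''$ are small, then
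\[m(\{x\in Q\cap\Pi:F\le3\epsilon^2\})\lesssim R^{-\beta_s}\,m(\{x\in Q\cap\Pi:F\le CR^2\epsilon^2\}).\tag{4.3}\]

For $B\ge1$, let $X(q,B,\epsilon,\rho)$ be the set of $(x,\tau)\in Q\times[0,1]$ at which
\[|H_j|\rho^j\le\epsilon\min(1,B^{q-j})\quad(0\le j\le n+1),\qquad|H_q|\rho^q\ge\epsilon/2.\]

\begin{lemma}
There is a constant $C$, and for each $B\ge1$ there is a $c_B>0$, such that for small $T$ and $\epsilon\le c_B$,
\[\sum_{\rho\le c_B}m(X(q,B,\epsilon,\rho))\le C\epsilon^{1/2}+CB^{-1-q\beta_{s(q)}}\,\bar V(CB^q\epsilon).\]
Here $\rho$ runs over powers of two.
\end{lemma}

\begin{proof}
Write $X=X(q,B,\epsilon,\rho)$ and $s=s(q)$. We first enlarge $X$ in the $x$ variables. We seek a set $Y\subset Q\times[0,1]$ with $m(X)\lesssim B^{-q\beta_s}m(Y)$ on which
\[|H_j|(B\rho)^j\lesssim B^q\epsilon\quad(0\le j\le n+1),\qquad|H_{q-1}|\rho^{q-1}\le2\epsilon,\qquad\frac\epsilon4\le|H_q|\rho^q\le2\epsilon.\tag{4.4}\]
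If $s=0$ we take $Y=X$.

Suppose $s\ge1$, and let $c_1$ be a small constant independent of $B$. The condition $|H_1|\le\epsilon/\rho$ confines $x$ to a slab of measure $O(\epsilon/(\rho T^{a'}))$. So the values of $\rho$ with $\rho T^{a'}\ge c_1\epsilon^{1/2}$ contribute $O(\epsilon^{1/2})$ in total, and we discard them.

For the remaining $\rho$, fix a $\tau$ for which the slice of $X$ is nonempty. Take $\ell=\ell_{Te^\tau}$ and $\ell'=\epsilon^{-1/2}\rho H_1$. Take $\ell''=\epsilon^{-1/2}\rho^2H_2$ if $s=2$, and $\ell''=0$ if $s=1$. The functions $\ell'$ and $\ell''$ have gradients $O(c_1)$ and are at most $\epsilon^{1/2}$ in size at some point of $Q$. So all coefficients are small. Also $F\le3\epsilon^2$ on $X$.

Let $Y$ consist of the $(x,\tau)$ such that $F\le CB^{2q}\epsilon^2$ and the $s$-plane through $x$ contains a point $x^*$ with $(x^*,\tau)\in X$. Then $(4.3)$ with $R=B^q$ gives $m(X)\lesssim B^{-q\beta_s}m(Y)$. On $Y$ we have $|H|\lesssim B^q\epsilon$, and since $q\ge2s$,
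\[|H_j|\rho^j\lesssim B^{q/2}\epsilon\le B^{q-j}\epsilon\qquad(1\le j\le s).\]
For $j>s$, part 2 of Lemma 2.2 with $v=x-x^*$ gives
\[|H_j(x,\tau)-H_j(x^*,\tau)|\le CB^{q/2}\epsilon\rho^{-s}\le\tfrac14B^{-n-1}\epsilon\rho^{-j},\]
provided $c_B$ is small. Since $q-1>s$, this proves $(4.4)$.

Next we enlarge $Y$ in the $\tau$ variable. We may assume $Bc_B\le1$. For fixed $x$, part 3 of Lemma 2.2 and $(4.4)$ show that the set of $\tau$ with $(x,\tau)\in Y$ has measure $O(\rho)$. Suppose it contains $\tau_0$. By part 4 of Lemma 2.2, for $|\tau-\tau_0|\le B\rho$ we have $|H|\lesssim B^q\epsilon$ and $|H_{q+1}|\lesssim B^{-1}\epsilon\rho^{-q-1}$. So for a small constant $c$, all $\tau\in[0,1]$ with $|\tau-\tau_0|\le cB\rho$ give points of
\[Z_\rho=\{(x,\tau)\in Q\times[0,1]:|H|\le CB^q\epsilon,\ \epsilon/8\le|H_q|\rho^q\le3\epsilon\}.\]
Hence $m(Y)\lesssim B^{-1}m(Z_\rho)$. The sets $Z_\rho$ have bounded overlap, and the lemma follows by summing.
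\end{proof}

Fix an integer $K$ with $c_0(K-1)\ge n+2$. For a large $A$ to be chosen, put $A_i=A^{K^i}$ and $B_i=A_i/(2A_{i-1})$. Let $\epsilon$ be small in terms of $A$, and consider the points where $|H|\le\epsilon$.

Let $C_A$ be a large constant depending on $A$. The points with $\Lambda\le C_A\epsilon$ satisfy $|f|\lesssim C_A\epsilon$, so they form a set of measure $O(C_A\Phi(\epsilon))$. At the other points, $(4.1)$ makes $\delta$ as small as we wish in terms of $A$.

The index attaining the maximum in $E(\rho)$ changes at most $n$ times as $\rho$ increases. So for some $1\le i\le n+1$ and some $q$, we have $E(\rho)=|H_q|\rho^q$ throughout $[A_{i-1}\delta,A_i\delta]$. Take the power of two $\rho\in[A_{i-1}\delta,2A_{i-1}\delta)$. Take $\epsilon'$ with $\epsilon'/\epsilon$ a power of two and $\epsilon'/2<E(\rho)\le\epsilon'$. Then
\[\epsilon\le\epsilon'\le2(2A_{i-1})^{n+1}\epsilon.\]
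Evaluating $E$ at $\rho$ and at $B_i\rho$ shows that the point lies in $X(q,B_i,\epsilon',\rho)$. Lemma 4.1 now gives
\[\bar V(\epsilon)\le C_A'\Phi(\epsilon)+C\sum_{i,q,\epsilon'}B_i^{-1-q\beta_{s(q)}}\,\bar V(CB_i^q\epsilon'),\tag{4.5}\]
with $C$ independent of $A$. For $\epsilon$ that is not small, $(4.5)$ holds trivially after increasing $C_A'$.

Fix $\epsilon_0>0$, and let $\Omega=\sup_{\epsilon\ge\epsilon_0}\bar V(\epsilon)/\Phi(\epsilon)$, which is finite. By $(4.2)$ and $(4.5)$,
\[\Omega\le C_A'+C\Omega\sum_{i=1}^{n+1}B_i^{-c_0}A_{i-1}^{n+1}\le C_A'+C'A^{-1}\Omega.\]
For large $A$ we get $\Omega\le2C_A'$, independently of $\epsilon_0$ and $T$. This proves parts 1 and 2. \qed

\subsection{The proof of part 3}

Choose $g_1<\min(g_{x_0},1)$ with $\alpha<\Gamma_n(g_1)$. Put $h=1/g_1$ and $b=1/\Gamma_n(g_1)-h\ge0$. We may assume $\epsilon$ is small. The points with $|H|\le\epsilon$ and $\Lambda\le C\epsilon$ form a set of measure $O(\epsilon^{g_1})$.

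Divide the other points with $|H|\le\epsilon$ into $O(|\ln\epsilon|^2)$ sets $X$, on each of which $\rho\le\delta<2\rho$ and $\lambda/2<\Lambda\le\lambda$. By $(4.1)$, $\lambda\sim\epsilon\rho^{-\kappa}$ for some $\kappa\in[1,n+1]$. On $X$ we have $|H_j|\le\epsilon\rho^{-j}$ for $0\le j\le n+1$. At each point of $X$, some $j\ge1$ also satisfies $|H_j|\ge\epsilon(2\rho)^{-j}$. Since $|f|\lesssim\lambda$ on $X$, part 3 of Lemma 2.2 gives
\[m(X)\lesssim\rho\lambda^{1/h}.\tag{4.6}\]
We claim that also
\[m(X)\lesssim\rho^{\Sigma(\kappa)},\qquad\Sigma(\kappa)=\sum_{j\ge1}(\kappa-j)_+.\tag{4.7}\]

Let $c$ be a small constant, and let $q\le n+1$ be the largest integer with $\epsilon\rho^{-q}\le c\lambda$. If there is no such $q\ge1$, then $\rho^{\Sigma(\kappa)}\gtrsim1$ and $(4.7)$ is trivial.

At a point of $X$, more than $q$ of the numbers $T^{a_i}|\psi_i(x)|$ exceed $c\lambda$. For suppose that only $q'\le q$ of them do. Solving the equations $(2.3)$ with $1\le j\le q'$ for these terms gives $\Lambda=O(c\lambda)$, a contradiction. As the $\psi_i$ are bounded on $Q$, it follows that $r\ge q+1$ and $T^{a_{q+1}}\gtrsim\lambda$.

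The coefficients of the linear part of $\ell_t$ span a subspace of codimension at most one in the span of the $c_i$. So this linear part equals $\sum_it^{a_i'}(1+O(t))x_i'$, for suitable linear coordinates $x'$ and at least $r-1$ increasing exponents with $a_i'\le a_{i+1}$. The Jacobian of $(H_1,\dots,H_q)$ with respect to $(x_1',\dots,x_q')$ is therefore comparable to $\prod_{i\le q}T^{a_i'}\gtrsim\lambda^q$. For each $\tau$, the slice of $X$ thus has measure
\[\lesssim\prod_{j\le q}\frac{\epsilon\rho^{-j}}\lambda\sim\prod_{j\le q}\rho^{\kappa-j}\lesssim\rho^{\Sigma(\kappa)}.\]
The last step uses $\rho^{\kappa-j}\gtrsim1$ for $q<j\le n+1$. This proves $(4.7)$.

The function $\Sigma$ is linear between integers, and $\Sigma(j)=j(j-1)/2$. So $(1.4)$ implies $\kappa-h\le b\Sigma(\kappa)$ on $[1,n+1]$. By $(4.6)$ and $(4.7)$,
\[m(X)^{h+b}\lesssim\epsilon\rho^{\,h-\kappa+b\Sigma(\kappa)}\le\epsilon.\]
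Hence $\bar V(\epsilon)\lesssim\epsilon^{\Gamma_n(g_1)}|\ln\epsilon|^2\lesssim\epsilon^\alpha$. \qed

\section{The proof of Theorem 1.2 and of the sharpness statements}

\subsection{The construction}

Denote points of $\R^n$ by $z=(z_1,\dots,z_n)$, and put $z_0=1$ and $s=z_1$. Define
\[v_i(t,z)=\sum_{a=0}^i\binom iaz_a(-t)^{i-a},\qquad w_i=v_i(s,z).\]
Then $w_0=1$ and $w_1=0$, and $(s,w_2,\dots,w_n)$ are global polynomial coordinates with Jacobian one. The moment curve $z_i=s^i$ is given by $w_2=\dots=w_n=0$. For an integer $N>n$, consider the affine functions
\[L_t(z)=\sum_{i=0}^n\binom Nit^{N-i}v_i(t,z),\]
whose coefficients tend to zero with $t$. Since $\partial_tv_i=-iv_{i-1}$, telescoping and Taylor's formula give
\[\partial_tL_t=(N-n)\binom Nnt^{N-n-1}v_n(t,z),\qquad v_n(t,z)=\sum_{i=0}^n\binom niw_i(s-t)^{n-i}.\tag{5.1}\]

Take positive integers $p_2,\dots,p_n$ with $\sigma=\sum_i\frac1{2p_i}\ge1$. Take positive even integers $q,M,N$ with $N\ge qM$, and a number $b>1$ with $b\le q/(2ip_i)$ for all $i$. Put
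\[\Psi=\sum_{i=2}^nw_i^{2p_i}-s^q,\qquad f_0=s^N+\Psi^M,\qquad f_1=f_0+\sum_{i=2}^n\binom Nis^{N-i}w_i=L_s(z)+\Psi^M.\]

\begin{lemma}
Both $f_0$ and $f_1$ have index
\[g=\frac1M+\frac{1+q(\sigma-1)}N.\]
For small $t>0$, let $\epsilon=t^{N+(n+1)(b-1)}$ and $E_t=\{z:|s-t|\le t^b,\ |\Psi|\le\epsilon^{1/M}\}$. Then $|f_1-L_t|\lesssim\epsilon$ on $E_t$, and $m(E_t)\sim\epsilon^\gamma$, where
\[\gamma=\frac1M+\frac{b+q(\sigma-1)}{N+(n+1)(b-1)}.\]
\end{lemma}

\begin{proof}
The set $\{w:\sum w_i^{2p_i}\le a\}$ has measure $Ca^\sigma$. So for fixed $s$,
\[m(\{w:|\Psi|\le a\})\sim a(s^q+a)^{\sigma-1}.\tag{5.2}\]
Take $a=\lambda^{1/M}\le\lambda^{q/N}$ and integrate over $|s|\le\lambda^{1/N}$. This gives $m(\{f_0\le\lambda\})\sim\lambda^g$ for small $\lambda$. Where $f_0=\lambda$, we have $|w_i|\lesssim\lambda^{q/(2p_iN)}\le\lambda^{ib/N}$, and so $s^{N-i}w_i=o(\lambda)$. Thus $f_1\sim f_0$ near the origin, and the two indices agree.

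On $E_t$ we have $s\sim t$ and $|\Psi|\le t^q$. Hence $|w_i|\lesssim t^{q/(2p_i)}\le t^{ib}$. By $(5.1)$, $|v_n(t',z)|\lesssim t^{nb}$ for $t'$ between $s$ and $t$, and therefore $|L_s-L_t|\lesssim t^{N-n-1}t^{(n+1)b}=\epsilon$. Also $\Psi^M\le\epsilon$. Finally, $(5.2)$ gives $m(E_t)\sim t^{b+q(\sigma-1)}\epsilon^{1/M}=\epsilon^\gamma$.
\end{proof}

To pass to Fourier transforms, suppose $\phi\ge0$ and $|\widehat{\phi\mu}(\xi)|\lesssim(1+|\xi|)^{-\alpha}$ with $\alpha<1$. Choose a Schwartz function $\chi\ge\chi_{[-1,1]}$ with $\hat\chi$ compactly supported. For every unit vector $v$ and real $a$,
\[\int_{|v\cdot x-a|\le\epsilon}\phi\,d\mu\le\int\chi\Big(\frac{v\cdot x-a}\epsilon\Big)\phi\,d\mu\lesssim\epsilon\int_{|\lambda|\le C/\epsilon}|\widehat{\phi\mu}(\lambda v)|\,d\lambda\lesssim\epsilon^\alpha.\tag{5.3}\]
So slabs of thickness $O(\epsilon)$ and $\phi\mu$-measure $\gtrsim\epsilon^\gamma$, with $\gamma<1$, exclude every decay exponent $\alpha>\gamma$.

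\subsection{The proof of Theorem 1.2 and of part 3 of Theorems 1.3 and 1.4}

Let $n\ge5$, and take $p_i=1$, $b=2$, and
\[M=\lfloor(n+1)(n-3)/2\rfloor,\qquad N=q(n+1)(n-3)/2,\]
where $q\ge4(n+1)$ is a multiple of $4$. The integer $M\ge6$ is even: it equals $2\cdot\frac{n+1}2\cdot\frac{n-3}2$ for odd $n$, and $\frac{n(n-2)}2-2$ for even $n$. Since $q(\sigma-1)=N/(n+1)$, Lemma 5.1 gives
\[g=\Theta_n+\frac1N<\frac12,\qquad\gamma=\Theta_n+\frac1{N+n+1}<g.\tag{5.4}\]
Here $N$ can be arbitrarily large. On $E_t$ we have $|f_1-f_0|\lesssim t^{N-n+q/2}\le t^{N+n+1}=\epsilon$. Thus $|f_0-L_t|\lesssim\epsilon$ there as well.

Define
\[D=\{(z,y)\in\R^n\times\R:y^2+f_0(z)<1\}.\]
This set is bounded. In the coordinates $(s,w)$, a critical point of $f_0$ has $\Psi=0$ or $w=0$, and in either case it must be the origin. So $\partial D$ is a real analytic hypersurface.

We claim that the second fundamental form of $\partial D$ vanishes only at $(0,\pm1)$. Where $y=0$, it is nonzero in the vertical direction. Where $y\ne0$, its vanishing is equivalent to
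\[\nabla^2f_0=-\frac{\nabla f_0\otimes\nabla f_0}{2y^2}.\tag{5.5}\]
For fixed $s$, the vector $w$ is an invertible affine function of $(z_2,\dots,z_n)$. The Hessian of $f_0$ in $w$ is $2M\Psi^{M-1}$ times the identity plus a matrix of rank at most one. If $\Psi\ne0$ it has rank at least $n-2>1$, contradicting $(5.5)$. If $\Psi=0$, then $\nabla^2f_0=\nabla^2(s^N)$ is positive semidefinite, so $(5.5)$ forces $s=0$ and then $z=0$. This proves the claim. By Van der Corput's lemma, $g_x\ge\frac12$ at all other points of $\partial D$.

Near $x_0=(0,1)$ the boundary is $y=1-\frac12f_0+O(f_0^2)$, and the point $(0,-1)$ is symmetric to it. So the index of $D$ is the number $g$ in $(5.4)$. The function $f_0$ has order $d=2M$ and equals $|z|^{2M}$ on $\{s=0\}$. Hence $g'_{x_0}=1/M$ and $\theta_{x_0}=\Theta_n$.

On $E_t$ we have $f_0^2\lesssim t^{2N}\le\epsilon$. So the part of $\partial D$ near $x_0$ above $E_t$ lies within $C\epsilon$ of the hyperplane
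\[P_t=\{(z,y):y=1-\tfrac12L_t(z)\},\]
and it has measure comparable to $\epsilon^\gamma$. By $(5.3)$, part 3 of Theorem 1.4 follows.

Suppose $|\widehat{\chi_D}(\xi)|\lesssim|\xi|^{-1-\alpha}$. By $(2.2)$, the measure $\nu_{n+1}\mu$ has decay exponent $\alpha$. Multiplication by a smooth compactly supported function preserves this decay, so $\phi\mu$ has it too for $\phi$ supported near $x_0$. Thus $\alpha\le\gamma$, which proves part 3 of Theorem 1.3.

For Theorem 1.2, take $S=\partial D$ and $\gamma<1/p<g$, so that $p>2$. At each point $x$ where a hyperplane $P$ meets $S$, it is either transverse to $S$ or tangent with $g_x\ge g$. In both cases ${\rm dist}(\cdot,P)^{-1/p}$ is integrable near $x$. This proves part 1.

Write $P_t=\{x:v\cdot x=a\}$ with $|v|=1$, so that $a\to1$ as $t\to0$. Let $u$ be the indicator function of $\{x:|v\cdot x|\le2C\epsilon,\ |x|\le R\}$, with $R$ large and fixed. Suppose $|x|\le3$ and $a\le v\cdot x\le2a$. Using the dilation factor $v\cdot x/a$, we find that $\mathcal Mu(x)\gtrsim\epsilon^\gamma$. Therefore
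\[\|\mathcal Mu\|_p/\|u\|_p\gtrsim\epsilon^{\gamma-1/p}\to\infty,\]
which proves part 2. \qed

\smallskip
For instance, in $\R^6$ one can take $(M,q,N)=(6,24,144)$. The conjecture then fails for $\frac{144}{49}<p<\frac{50}{17}$.

\subsection{The proof of part 4 of Theorem 1.4}

For large $n$, put $K=\lfloor n^{3/2}\rfloor$ and $p_i=\lfloor K/i\rfloor$. Then $\sigma=(1+o(1))n^2/(4K)\to\infty$. Let $M$ be an even integer within $1$ of $(n+1)(\sigma-1)/2$. For large even $q$, take $N=qM$ and $b=q/(2K)$, and consider the graph of $f_1$. As $q\to\infty$, Lemma 5.1 gives
\[g\to\frac\sigma M=(1+o(1))\frac2n,\qquad g-\gamma\to\frac{(n+1)(\sigma-1)-M}{M(2KM+n+1)}=(1+o(1))\frac4{n^3},\]
where $o(1)$ refers to $n\to\infty$. Taking $q$ large enough for each $n$, we get $\gamma=g-(\frac12+o(1))g^3$. By $(5.3)$, no decay exponent greater than $\gamma$ is possible. \qed

\section{References}
\setlength{\parskip}{0.3em}

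\noindent [AGuV] V. Arnold, S. Gusein-Zade, A. Varchenko, {\it Singularities of differentiable maps, Volume II}, Birkh\"auser, 1988.

\noindent [BaGuZhZo] S. Basu, S. Guo, R. Zhang, P. Zorin-Kranich, {\it A stationary set method for estimating oscillatory integrals}, J. Eur. Math. Soc. {\bf 28} (2026), 2067--2100.

\noindent [Be] B. Berndtsson, {\it Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains}, Ann. Inst. Fourier {\bf 56} (2006), 1633--1662.

\noindent [BiM] E. Bierstone, P. Milman, {\it Semianalytic and subanalytic sets}, Publ. Math. IHES {\bf 67} (1988), 5--42.

\noindent [BrNaW] J. Bruna, A. Nagel, S. Wainger, {\it Convex hypersurfaces and Fourier transforms}, Ann. of Math. {\bf 127} (1988), 333--365.

\noindent [CLR] G. Comte, J.-M. Lion, J.-P. Rolin, {\it Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. {\bf 44} (2000), 884--888.

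\noindent [DMM] L. van den Dries, A. Macintyre, D. Marker, {\it The elementary theory of restricted analytic fields with exponentiation}, Ann. of Math. {\bf 140} (1994), 183--205.

\noindent [G1] M. Greenblatt, {\it Fourier transforms of indicator functions, lattice point discrepancy, and the stability of integrals}, arXiv:1810.10507.

\noindent [G2] M. Greenblatt, {\it Maximal averages over hypersurfaces and the Newton polyhedron}, J. Funct. Anal. {\bf 262} (2012), 2314--2348.

\noindent [G3] M. Greenblatt, {\it Convexity, Fourier transforms, and lattice point discrepancy}, arXiv:2402.16636.

\noindent [G4] M. Greenblatt, {\it Fourier decay and $L^p$ Sobolev smoothing for weighted hypersurface measures in $\R^3$}, arXiv:2606.30446.

\noindent [IkKeM] I. Ikromov, M. Kempe, D. M\"uller, {\it Estimates for maximal functions associated to hypersurfaces in $\R^3$ and related problems of harmonic analysis}, Acta Math. {\bf 204} (2010), 151--271.

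\noindent [IkM] I. Ikromov, D. M\"uller, {\it Uniform estimates for the Fourier transform of surface carried measures in $\R^3$ and an application to Fourier restriction}, J. Fourier Anal. Appl. {\bf 17} (2011), 1292--1332.

\noindent [IkT] I. Ikromov, G. Toshpulatov, {\it Sharp estimates for the Fourier transform of surface-carried measures and maximal operators associated with hypersurfaces in $\R^4$ with vanishing Gaussian curvature}, arXiv:2602.18163.

\noindent [ISa1] A. Iosevich, E. Sawyer, {\it Maximal averages over surfaces}, Adv. Math. {\bf 132} (1997), 46--119.

\noindent [ISa2] A. Iosevich, E. Sawyer, {\it Oscillatory integrals and maximal averages over homogeneous surfaces}, Duke Math. J. {\bf 82} (1996), 103--141.

\noindent [Ka] V. N. Karpushkin, {\it A theorem concerning uniform estimates of oscillatory integrals when the phase is a function of two variables}, J. Soviet Math. {\bf 35} (1986), 2809--2826.

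\noindent [LLOO] J. B. Lee, J. Lee, J. Oh, S. Oh, {\it Maximal averages and non-transversality}, arXiv:2601.01880.

\noindent [P] A. Parusi\'nski, {\it Subanalytic functions}, Trans. Amer. Math. Soc. {\bf 344} (1994), 583--595.

\noindent [PSSt] D. H. Phong, E. M. Stein, J. Sturm, {\it On the growth and stability of real-analytic functions}, Amer. J. Math. {\bf 121} (1999), 519--554.

\noindent [ShS] R. Shakarchi, E. Stein, {\it Functional analysis}, Princeton Lectures in Analysis {\bf 4}, Princeton University Press, 2011.

\noindent [V] A. N. Varchenko, {\it Newton polyhedra and estimates of oscillatory integrals}, Functional Anal. Appl. {\bf 10} (1976), 175--196.

\end{document}
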